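\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newcommand{\nib}[1]{\medskip\noindent{\bf #1}}
\newcommand{\sm}{\setminus}
\def\qed{\hfill$\Box$\medskip}
\title{Decomposing regular tournaments into oriented Hamilton cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Kelly's conjecture, proved for large $n$ by K\"uhn and Osthus, says that every regular tournament on $n$ vertices decomposes into directed Hamilton cycles. We solve the corresponding problem for every orientation $H$ of the $n$-cycle, again for large $n$. Every regular tournament decomposes into copies of $H$, unless $n\equiv3$ mod $4$ and all but one of the vertices of $H$ are sources or sinks. In that case no decomposition exists, but one can find all but one of the required copies.
\end{abstract}

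\section{Introduction}

A tournament is \emph{regular} if all its indegrees and outdegrees are equal. Its order $n$ is then odd. Kelly (see \cite{Moon}) conjectured in the 1960s that the edges of such a tournament can be partitioned into $(n-1)/2$ directed Hamilton cycles. K\"uhn, Osthus and Treglown \cite{KOT} proved an approximate version, and K\"uhn and Osthus \cite{KO} proved the conjecture for all large $n$.

A second line of research concerns Hamilton cycles whose edges have arbitrary prescribed directions. Thomason \cite{Th} confirmed a conjecture of Rosenfeld by showing that every large tournament contains every non-directed orientation of a Hamilton cycle (see also Havet \cite{Ha}). H\"aggkvist and Thomason \cite{HT} found every orientation in any oriented graph of minimum semidegree $(5/12+o(1))n$, and L.~Kelly \cite{Ke} reduced the constant to $3/8$. Applied greedily, the latter result gives about $n/16$ edge-disjoint copies of any orientation in a regular tournament.

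Much more is known when the host graph is random-like. Ferber and Long \cite{FL} proved that random digraphs can be almost decomposed into arbitrarily oriented Hamilton cycles. Following the solution of the Oberwolfach problem in \cite{GJKKO}, Keevash and Staden \cite{KSt} obtained exact decompositions of dense typical graphs and digraphs into prescribed cycle factors. A regular tournament can be very far from random, so these results leave open the following common extension of the problems of Kelly and Rosenfeld.

\nib{Question.} For which orientations $H$ of the $n$-cycle does every regular tournament on $n$ vertices decompose into copies of $H$?

\medskip
We answer this for all large $n$. As $n$ is odd, $H$ has a vertex that is neither a source nor a sink. Call $H$ \emph{almost antidirected} if it has only one such vertex.

\begin{theo}\label{main}
There is $n_0$ such that the following holds for every regular tournament $T$ on $n\ge n_0$ vertices and every orientation $H$ of the $n$-cycle.

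(i) If $n\equiv1$ mod $4$, or $H$ is not almost antidirected, then $T$ decomposes into copies of $H$.

(ii) Otherwise $T$ has no such decomposition, but it decomposes into $(n-3)/2$ copies of $H$ and one directed Hamilton cycle.
\end{theo}

The directed case is the theorem of K\"uhn and Osthus, which we do not use. As far as we know, all other cases are new.

The proof combines the nibble with the absorbing method of R\"odl, Ruci\'nski and Szemer\'edi \cite{RRS}. As in recent work on designs (see \cite{BKLO} and especially \cite{DP}), we push the uncovered edges into a sparse reserve, for which an absorber has been built in advance. The difficulty is that an arbitrary orientation is rigid. Rerouting a directed Hamilton cycle only has to preserve connectivity, whereas here every piece must end up in a place with the right pattern. We therefore rearrange a copy of $H$ only inside boundedly many short subpaths with a common pattern at a time, and coordinate these local changes by a sparse system of linear relations.

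Section 2 collects our tools. In Section 3 we decide which vertices will be the sources and sinks of each copy. Section 4 contains the approximate decomposition and Section 5 the absorber. We prove Theorem \ref{main} in Section 6 and end with some open problems.

\nib{Notation.} An edge directed from its \emph{tail} $x$ to its \emph{head} $y$ is written $xy$, and digraphs are often identified with their edge sets. We use $N^\pm_G$ and $d^\pm_G$ for out- and inneighbourhoods and their sizes. The minimum semidegree of $G$ is the least of all these sizes. Throughout, $T$ is a regular tournament with vertex set $V$, and $|V|=n=2m+1$. Vertices of $H$ are called \emph{positions}. We say that $G$ has \emph{density} $p$ if all its indegrees and outdegrees are $(p+o(1))n$. Error terms are uniform over vertices, and $\alpha\ll\beta$ means that $\alpha$ is sufficiently small in terms of $\beta$. By Chernoff bounds we also mean their hypergeometric and Hoeffding forms.

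\section{Preliminaries}

\subsection{Nearly regular oriented graphs}

A pair of distinct vertices $x,y$ is \emph{$\gamma$-good} if all four sets $N^\pm_T(x)\cap N^\pm_T(y)$ have size at least $\gamma n$. It is \emph{good} if it is $10^{-6}$-good. Our first lemma is a variant of \cite[Lemma 2.2]{KSu}.

\begin{lemma}\label{good}
For fixed $\gamma>0$ and large $n$, each vertex $x$ forms a $\gamma$-good pair with all but at most $9\gamma n$ vertices.
\end{lemma}

\nib{Proof.} If $y\in N^+(x)$ has outdegree $a$ and indegree $b$ in $T[N^+(x)]$, then by regularity the four sets have sizes $a,a,b,b+1$. A tournament has at most $2\gamma n+1$ vertices of outdegree less than $\gamma n$, and likewise for indegree. The same argument applies to $N^-(x)$. \qed

Thus the subgraph $T_0$ of edges joining good pairs has minimum semidegree at least $(1/2-10^{-5})n$. The next two results are due to Keevash and Sudakov \cite[Lemmas 6.1 and 6.2]{KSu} and to H\"aggkvist and Thomason \cite{HT}.

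\begin{lemma}\label{ks}
Let $0<c<10^{-4}$ and let $G$ be a large oriented graph on $n$ vertices with minimum semidegree at least $(1/2-c)n$. For any sets $X,Y$ of size at least $(1/2-c)n$, not necessarily disjoint, there are at least $n^2/60$ edges from $X$ to $Y$. For fixed $g\ge3$, every vertex is in at least $(n/10)^{g-1}$ directed $g$-cycles.
\end{lemma}

\begin{theo}\label{ht}
Every large oriented graph on $n$ vertices with minimum semidegree at least $0.45n$ contains every orientation of a Hamilton cycle.
\end{theo}

\begin{lemma}\label{hom}
Let $G$ and $g$ be as in Lemma \ref{ks}. Then $G$ contains every digraph with $o(n)$ vertices and bounded degree that has a homomorphism to the directed $g$-cycle.
\end{lemma}

\nib{Proof.} By averaging, some partition $V_1,\dots,V_g$ of $V(G)$ has $\Omega(n^g)$ directed cycles that visit the parts in order. Apply the regularity lemma, refining this partition, to the graph of edges going from some $V_j$ to $V_{j+1}$. One of the cycles survives the usual deletion of sparse and irregular pairs. It gives clusters $W_j\subseteq V_j$ such that consecutive pairs are regular and dense, and the embedding lemma (the Key Lemma of \cite{KSi}) applies. \qed

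\subsection{Matchings}

We use the following form of the nibble.

\begin{theo}\label{nibble}
Fix $r\ge2$. Let $\mathcal H$ be an $r$-uniform hypergraph with $n^{O(1)}$ edges, which may be repeated. Let $w$ be a nonnegative weighting of the edges with total weight at most $1+o(1)$ on each vertex and $O(1/n)$ on each pair of vertices. Then for any $n^{O(1)}$ functions $\omega:E(\mathcal H)\to[0,r]$ there is a matching $M$ such that each of them satisfies
\[\sum_{e\in M}\omega(e)\ge(1-o(1))\sum_e w(e)\omega(e)-\sqrt n.\]
\end{theo}

This follows from a theorem of Ehard, Glock and Joos \cite{EGJ}. They show in particular that if an $r$-uniform hypergraph has $\Delta^{O(1)}$ edges, degrees at most $\Delta$ and codegrees at most $\Delta^{1/2}$, then for any $\Delta^{O(1)}$ nonnegative functions $\omega$ with $\omega(E)\ge\Delta^{3/2}\max\omega$ some matching $M$ has $\omega(M)=(1+o(1))\omega(E)/\Delta$ for all of them. To deduce Theorem \ref{nibble}, give each edge a private extra vertex, keep each edge $e$ with probability $w(e)\sqrt n$, and use Chernoff bounds with $\Delta=(1+o(1))\sqrt n$.

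We also need the robustly matchable graphs of Montgomery \cite{Mo}. (For bounded $t$ a complete bipartite graph will do.)

\begin{lemma}\label{template}
There is an absolute constant $D$ such that for every $t\ge1$ there is a bipartite graph of maximum degree at most $D$, with parts $X$ and $Y_1\cup Y_2$ where $|X|=3t$ and $|Y_1|=|Y_2|=2t$, in which $X$ has a perfect matching to $Y_1\cup Y'$ for every $t$-set $Y'\subseteq Y_2$.
\end{lemma}

\section{Sources and sinks}

The \emph{type} of a position $q$ is $d^+_H(q)-1$. Let $n_t$ be the number of positions of type $t$. Then $n_1=n_{-1}=s$, say, and the number $\tau=n-2s$ of positions of type $0$ is odd.

In a decomposition of $T$ into copies of $H$, the $m$ types taken by a given vertex sum to zero. If $m$ is odd then one of them is $0$, so $m\tau\ge n$ and $\tau>1$. This proves the negative statement in Theorem \ref{main}(ii).

From now on we suppose that the rest of the theorem fails for a sequence of pairs $(T,H)$ with $n\to\infty$. We may assume that $s/n$ converges. Call a type $t$ \emph{rare} if $n_t=o(n)$, and \emph{common} otherwise. Fix $\sigma>0$ with $n_t\ge\sigma n$ for all common $t$, and let $Z$ be the set of positions of rare type.

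If type $0$ is rare and $m$ is odd, fix a spanning cycle $H_0\subseteq T$ using Theorem \ref{ht}. We take $H_0$ to be a copy of $H$ if $\tau\ge3$, and directed if $\tau=1$. In all other cases let $H_0$ be empty. Put $T'=T-H_0$ and let $I$ be an index set of size $e(T')/n$. We will reach a contradiction by decomposing $T'$ into copies of $H$ indexed by $I$.

The next lemma specifies the type $\chi_i(v)$ of each vertex $v$ in the $i$th copy. A map from positions to $V$ \emph{respects} $\chi_i$ if each position of type $t$ goes to $\chi_i^{-1}(t)$.

\begin{lemma}\label{scheme}
There are functions $\chi_i:V\to\{0,\pm1\}$ and $\phi_i:Z\to V$ for $i\in I$, a partition of $I$ into \emph{groups} of bounded size, and a set $U_J\subseteq V$ for each group $J$, with the following properties.
\begin{enumerate}
\item $|\chi_i^{-1}(t)|=n_t$ for all $i,t$, and $d^\pm_{T'}(v)=\sum_i(1\pm\chi_i(v))$ for all $v$.
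\item The $\phi_i$ are edge-disjoint embeddings of $H[Z]$ in $T'$, and $\phi_i$ respects $\chi_i$. Two positions of $Z$ with a common neighbour outside $Z$ are mapped to a good pair.
\item $|U_J|=n-o(n)$, and each vertex lies in $U_J$ for all but $o(n)$ groups $J$. On $U_J$ the functions $\chi_i$, $i\in J$, take only common values and sum to zero.
\end{enumerate}
\end{lemma}

\nib{Proof.} By Euler's theorem, the edges of a bipartite graph with even degrees can be given signs $\pm1$ that sum to zero at each vertex. We use this twice.

\nib{Case 1: no type is rare.} Let $U_J=V$, and use groups $\{i,i'\}$ with $\chi_{i'}=-\chi_i$. If $m$ is odd we also need a group of odd size. Let $g\ge3$ be the least odd number with $g\tau\ge n$, so that $g\tau=n+2r$ with $0\le r<\tau$. List $V$, writing $r$ of the vertices three times in a row, and deal the list cyclically into $g$ sets $N_i$ of size $\tau$. Each vertex is in an odd number of them. The bipartite graph joining $i$ to $V\sm N_i$ therefore has even degrees. Let $\chi_i$ be $0$ on $N_i$ and be given by the signs elsewhere.

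\nib{Case 2: types $\pm1$ are rare.} If $s=0$ there is nothing to do. Otherwise split $I$ into groups of sizes $3$ and $4$. For a group $J=\mathbb Z_g$ take disjoint $s$-sets $X_i$, $i\in J$. For each $i$ map the sources of $H$ bijectively to $X_i$ and the sinks to $X_{i+1}$. Join the image of a source to the image of a sink whenever $H$ has a directed path from one to the other. The resulting digraph has maximum degree at most $4$ and a homomorphism to the directed $g$-cycle.

Embed these digraphs one by one in $T_0$, avoiding the edges already used and the vertices already used $\sqrt{sn}$ times. This excludes $o(n)$ vertices and $o(n)$ edges at each vertex, so Lemma \ref{hom} applies. The embeddings define the $\phi_i$, and hence the $\chi_i$. Let $U_J$ be the set of vertices not used for $J$.

\nib{Case 3: type $0$ is rare.} Now $|I|$ is even. Let $X$ be the set of sources and sinks of $H_0$, so $|X|\in\{0,n-\tau\}$. In either case $|I|\tau-|X|$ is even and at least $2n/5$. Write it as $2\sum_j r_j$ with $n/5\le r_j\le n/2$. Take a random ordering of $X$, or of $V$ if $X$ is empty. Form a list consisting of $X$ in this order followed, for each $j$, by two copies of the initial segment of length $r_j$. The list has length $|I|\tau$, equal entries are at least $n/5$ apart, and $X$ is the set of vertices appearing an odd number of times.

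Cut the list into $O(\tau)$ blocks whose lengths are multiples of $\tau$ between $n/20$ and $n/5$. Each block is a uniformly random subset of the ordered set. So we may assume that $T_0$ induces minimum semidegree at least $0.49|W|$ on each block $W$.

Form $H_Z$ from $H[Z]$ by adding an edge, in either direction, between any two positions with a common neighbour outside $Z$. As $\tau=o(n)$, this is a union of oriented paths. By Theorem \ref{ht} we can tile the blocks in turn by copies of $H_Z$ in $T_0$, avoiding $H_0$ and all earlier tilings, which have only $O(\tau)$ edges at any vertex. This gives the maps $\phi_i$. Put $N_i=\phi_i(Z)$; each vertex is in $O(\tau)$ of these sets.

Pair each source $v$ of $H_0$ with a sink $v'$. Assign the pair to an index $i$ with $v,v'\notin N_i$, using each index at most twice, and put $\chi_i(v)=-1$ and $\chi_i(v')=1$. Split $I$ into groups $J=\{i,i'\}$. Let $E_J$ consist of $N_i\cup N_{i'}$ and the pairs assigned to $i$ or $i'$, together with one more vertex if this is needed to make $|E_J|$ odd. We choose these extra vertices to be distinct.

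In the bipartite graph joining each $i\in J$ to $E_J\sm N_i$, the set of vertices of odd degree is $X$. After deleting the edges whose signs are already chosen, all degrees are even. Signing the remaining edges, and putting $\chi_i=0$ on $N_i$, defines $\chi_i$ on $E_J$. Finally, $U_J=V\sm E_J$ has even size, and there we take any $\pm1$-valued functions $\chi_i=-\chi_{i'}$ with sum zero. \qed

Let $F$ be the union of the copies $\phi_i(H[Z])$. By property 3 it has maximum degree $o(n)$, so $G_0=T'-F$ has density $1/2$.

We now randomise. Independently for each group $J$, compose all the functions $\chi_i$, $i\in J$, with one uniformly random permutation of $U_J$. This preserves the three properties. Let $K$ be a union of groups. Property 3 gives
\begin{equation}\label{bal}
\textstyle\sum_{i\in K}\chi_i(v)=o(n)\quad\text{for all }v.
\end{equation}
By Chernoff bounds the following hold with high probability. For every $i\in K$, every common type $t$ and every set $X$ in a given family of $n^{O(1)}$ sets,
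\begin{equation}\label{split}
|X\cap\chi_i^{-1}(t)|=|X|n_t/n+o(n).
\end{equation}
For fixed $k$, all distinct vertices $v_1,\dots,v_k$ and all common types $t_1,\dots,t_k$,
\begin{equation}\label{types}
|\{i\in K:\chi_i(v_j)=t_j\text{ for all }j\}|=|K|\textstyle\prod_j(n_{t_j}/n)+o(n).
\end{equation}

\section{Packing by the nibble}

Let $G$ be a spanning subgraph of $T$. Its \emph{target sets} are the sets of the following two kinds:
\begin{itemize}
\item[(a)] $\{u\in N_G^\pm(x):u,y\text{ is a good pair}\}$, for any vertices $x,y$;
\item[(b)] $N_G^\pm(x)\cap N_G^\pm(y)$, for any good pair $x,y$.
\end{itemize}
We call $G$ \emph{$\beta$-rich} if, for every target set $Y$ and vertex $v$, there are at least $\beta n$ vertices $u\in Y\sm\{v\}$ for which all four sets $N_G^\pm(u)\cap N_G^\pm(v)$ have size at least $\beta n$.

If $G$ has density at least $1/2-10^{-9}$, then it is $10^{-8}$-rich. Indeed, its target sets have size at least $9\cdot10^{-7}n$, and Lemma \ref{good} applies with $\gamma=2\cdot10^{-8}$. If we keep each edge of a $\beta$-rich digraph with probability $\rho$, the result is $\rho^2\beta/2$-rich with high probability.

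A family of subpaths of $H$ is \emph{spaced} if its members are at distance at least $3$ from each other and from $Z$, ignoring directions. An embedding of a spanning subgraph of $H$ is an \emph{$i$-embedding in $G$} if it extends $\phi_i$, respects $\chi_i$, and maps the edges outside $H[Z]$ into $G$.

\begin{lemma}\label{pack}
For all $\alpha,\beta\in(0,1)$ there is $\kappa>0$ as follows. Let $G\subseteq G_0$ be $\beta$-rich with density $p$. Let $K$ be a union of groups with $|K|\le(1-\alpha)pn$, whose random permutations are independent of $G$. Then with high probability both of the following hold.

(i) There are edge-disjoint $i$-embeddings of $H$ in $G$, one for each $i\in K$.

(ii) Suppose $|K|\le\kappa n$. For each $i\in K$ let $M_i$ be any spaced set of at most $\kappa n$ edges of $H$, and let $\psi_i$ be any injection from their ends to $V$ that respects $\chi_i$. Then there are edge-disjoint $i$-embeddings of the graphs $H-M_i$ in $G$ that extend the $\psi_i$.
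\end{lemma}

\nib{Proof.} Put each edge of $G$ into a reserve $D$ with probability $\alpha/2$. Then $G'=G-D$ has density $p'=(1-\alpha/2)p$. By Chernoff bounds we may assume that, for every target set $Y$ of $D$ and every $v$, at least $\alpha^2\beta n/5$ vertices $u\in Y$ have all four sets $N^\pm_{G'}(u)\cap N^\pm_D(v)$ of size at least $\alpha\beta n/5$. We may also assume (\ref{types}), and that (\ref{split}) holds for all these sets and for the neighbourhoods in $G'$. Choose
\[\kappa\ll1/\ell\ll\theta\ll\alpha,\beta,\sigma.\]

\nib{Embedding short paths.} Fix a spaced family of subpaths of $H$ with $\ell$ positions each, called \emph{windows}, such that all but $5n/\ell$ positions are interior to a window. We form a $2\ell$-uniform hypergraph. For each $i\in K$, window $W$ and embedding of $W$ in $G'$ respecting $\chi_i$, it has a hyperedge consisting of the pair $(i,W)$, the pairs $(i,v)$ with $v$ in the image, and the edges of the image. If the positions of $W$ have types $t_1,\dots,t_\ell$, give this hyperedge weight $p'^{\,1-\ell}/\prod_j n_{t_j}$.

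By (\ref{split}), the embeddings of $W$ that extend a given valid embedding of $h\ge1$ consecutive positions have total weight $(1+o(1))p'^{\,1-h}/\prod n_t$, where the product is over those positions. Hence the weight on $(i,W)$ or on $(i,v)$ is at most $1+o(1)$. By (\ref{types}) the weight on an edge of $G'$ is at most $|K|/(p'n)+o(1)\le1$. The weight on any pair of these elements is $O(1/n)$.

Let $i\in K$, let $v$ have common type $t=\chi_i(v)$, and let $Y$ be a target set of $D$. A \emph{slot} for $(i,v,Y)$ is an interior position of an embedded window of copy $i$ which has type $t$ and image in $Y$, and whose two edges would be mapped into $D$ if its image were replaced by $v$. There are at least $\sigma n/2$ interior positions of type $t$. For each of them, the choice of $D$ gives at least $(\alpha\beta\sigma)^4n^3/200$ ways to embed it and its two neighbours so that it is a slot. Each way has weight at least $(1-o(1))n^{-3}$. So the weighted number of slots is at least $2\theta n$.

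Also, the weighted number of copies in which a given vertex is the image of an interior position is at least $(1-5/(\sigma\ell))|K|-o(n)$. Theorem \ref{nibble} now gives edge-disjoint partial embeddings such that
\begin{itemize}
\item every triple $(i,v,Y)$ has at least $\theta n$ slots, and
\item every vertex is the image of an interior position in all but $6n/(\sigma\ell)$ copies.
\end{itemize}
Counting windows as well, we can ensure that all but $o(n)$ windows are embedded in each copy.

Add $\phi_i$ to the $i$th partial embedding. For (ii), also discard the at most $4\kappa n$ windows that are within distance $2$ of $M_i$ or whose images meet that of $\psi_i$, and then add $\psi_i$. In each copy, all but $6n/\ell$ positions are now interior to surviving windows. The unembedded positions form intervals, which we call gaps. A gap with only one position lies between two positions of $Z$, whose images are a good pair.

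\nib{Filling the gaps.} We use an exchange in the manner of B\"ottcher, Montgomery, Parczyk and Person \cite{BMPP}. Treat the copies in turn, and fill each gap from one end. Let $q$ be the next position, $x$ the image of its predecessor, and $y$ the image of the position just beyond the gap. Let $Y$ be the target set of $D$ for $x,y$ with the directions required by $H$. It is of kind (a) if $q$ is not the last position of the gap, and of kind (b) if it is. In the latter case $x,y$ is a good pair, by the previous step or by the remark above.

By property 1 of Lemma \ref{scheme}, some vertex $v$ not yet in copy $i$ has the same type as $q$. Choose a slot $q'$ for $(i,v,Y)$, with image $u$. Move $u$ to the position $q$ and put $v$ at $q'$. This uses at most four edges of $D$.

Call a vertex \emph{heavy} if it meets at least $\theta n/20$ used edges of $D$. We require that
\begin{itemize}
\item $q'$ lies in a surviving window, and neither $q'$ nor a neighbour has been used as a slot;
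\item the images of $q'$ and its neighbours are not heavy;
\item the new edges are unused.
\end{itemize}
The first condition excludes $O(n/\ell)$ slots. As only $O(n^2/\ell)$ edges of $D$ are ever used, the second excludes $O(n/(\theta\ell))$.

Each copy has at most two edges of $D$ at a vertex. Once a vertex is heavy, it receives edges in a later copy only if it is not the image of an interior position of a surviving window there. This happens for at most $6n/(\sigma\ell)$ copies in (i), and at most $|K|\le\kappa n$ in (ii). So no vertex ever meets more than $\theta n/10$ used edges. The used edges at $x$, $y$ and $v$ thus exclude at most $4\theta n/10$ slots, and a suitable slot always exists. \qed

\section{The absorbing structure}

This section does not involve $H$. Throughout it, $R$ is an oriented graph on $V$ with indegrees and outdegrees at most $d$, where $d\ge n^{4/5}$ and $d/n$ is less than a small absolute constant. All implicit constants are absolute. We want a structure that can use up any subgraph of $R$ with given degrees, and which has only $O(d)$ edges at each vertex.

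\subsection{Squares}

We regard ordered pairs $xy$ as the basis vectors of $\mathbb Z^{V\times V}$. A vector is \emph{balanced} if all its row and column sums are zero. A \emph{square} is a vector $xy+x'y'-xy'-x'y$ on four distinct vertices. Note that the negative of a square is a square.

\begin{lemma}\label{squares}
There is a list of squares, with each vertex in $O(d)$ of them, such that every balanced vector $z\in\{0,\pm1\}^R$ is the sum of a sublist.
\end{lemma}

\nib{Proof.} It suffices to find such a list of balanced vectors of bounded $\ell^1$-norm with no loops in their supports. Indeed, if $b$ is such a vector and $x',y'$ are two further vertices, then
\[b=\sum_{xy}b_{xy}(xy+x'y'-xy'-x'y),\]
and we can choose the further vertices greedily so that each is used $O(d)$ times.

The construction combines Valiant's two-phase routing \cite{Va} with Gromov's averaging of cones \cite{Gr}. Let $k=\lfloor(n/2)^{1/4}\rfloor$ and identify a set $Y\subseteq V$ with $[k]^4$. This is the vertex set of a convex polytope $\Pi$, the product of four simplices, whose edges join points differing in one coordinate. Its $2$-faces are triangles and rectangles. Each vertex is in $O(k^2)$ of them, and each $2$-face is in at most $4k$ faces of dimension $3$.

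For $y,o\in Y$ let $P(y,o)$ be the path from $y$ to $o$ that changes the coordinates in order. We will twice use the following observation.
\begin{quote}
$(*)$ Suppose each point of $Y$ appears at most $N$ times in a list. Replace each entry $y$ by $P(y,o)$ with $o$ uniformly random. Then each point lies on at most $5N$ of the paths in expectation.
\end{quote}
Indeed, a given point can be reached after $j$ coordinates only from $k^j$ points $y$, and from each with probability $k^{-j}$.

Fix an injection $h:Y\to V\sm Y$ and an ordering of $Y$. Define a linear map $\iota$ from the $1$-chains of $\Pi$ to $\mathbb Z^{V\times V}$ by sending the edge from $y$ to $y'$ to $xy'-xy$, where $x=h(\min(y,y'))$. For any chain $c$, the row sums of $\iota(c)$ vanish and its column sums are given by $\partial c$.

Fix a permutation $f$ of $V$ and an at most $4$-to-$1$ map $g:V\to Y$, both without fixed points. For $e=xy\in R$ choose a random $o_e\in Y$ and put
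\[P_e=P(g(f(y)),o_e)-P(g(x),o_e),\]
\[W_e=xy-f(y)y+f(y)g(f(y))+\iota(P_e)-xg(x).\]
Each $W_e$ is balanced. By $(*)$ and Chernoff bounds we can fix the $o_e$ so that each point lies on $O(d)$ of the walks $P_e$.

Now let $z\in\{0,\pm1\}^R$ be balanced and put $\varphi=\sum_ez_eP_e$. Terms depending only on $x$ or only on $y$ cancel, so
\begin{equation}\label{route}
\partial\varphi=0\qquad\text{and}\qquad z=\sum_ez_eW_e-\iota(\varphi).
\end{equation}
It remains to write $\varphi$ as the boundary of a well-spread integer chain.

For an edge $\varepsilon$ of $\Pi$ from $y$ to $y'$, the closed walk $\varepsilon+P(y',o)-P(y,o)$ is the boundary of a signed sum $c_o(\varepsilon)$ of at most three rectangles and one triangle. All their vertices lie on $P(y,o)$ or $P(y',o)$. Extend $c_o$ linearly. As $\partial\varphi=0$, we have $\partial c_o(\varphi)=\varphi$ for every $o$.

For a $2$-face $\Phi$, let $u(\Phi)$ be the average over $o$ of the number of pairs $(e,\varepsilon)$ such that $\varepsilon$ is a step of $P_e$ and $\Phi$ occurs in $c_o(\varepsilon)$. This number does not depend on $z$. By $(*)$, $\sum_{\Phi\ni y}u(\Phi)=O(d)$ for every $y$. The average $c^*$ of the chains $c_o(\varphi)$ satisfies $|c^*(\Phi)|\le u(\Phi)$.

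To round $c^*$, fix one point $o$. Then $c^*-c_o(\varphi)$ is a real $2$-cycle. Since $\Pi$ is contractible, it equals $\partial b$ for a real $3$-chain $b$. Round the coefficients of $b$ down and put $c=c_o(\varphi)+\partial\lfloor b\rfloor$. This is an integer chain with $\partial c=\varphi$ and $|c(\Phi)|\le u(\Phi)+4k$.

By (\ref{route}), we may take the list consisting of all $\pm W_e$ and of $\lceil u(\Phi)\rceil+4k$ copies of each $\pm\iota(\partial\Phi)$. Each vertex is involved in $O(d+k^3)=O(d)$ of these vectors. \qed

\subsection{Stations}

The pairs in our squares need not be edges of $T$, and may be repeated many times. We now replace them by distinct edges. Fix $L_0\subseteq R$, and call $L\subseteq R$ \emph{admissible} if it has the same indegrees and outdegrees as $L_0$. Let $B$ be an oriented graph on $V$, edge-disjoint from $R$, such that
\begin{equation}\label{link}
|\{(u,w):bu,\,wu,\,wa\in B\}|\ge10^{-4}n^2\quad\text{for all }a,b\in V.
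\end{equation}
In particular, its minimum semidegree is at least $10^{-4}n$.

A \emph{station} consists of two disjoint sets of vertices of the same size, its tails and its heads. It is \emph{served} by a perfect matching directed from the tails to the heads.

\begin{lemma}\label{stations}
There are a set $A_1\subseteq B$ and a list of stations of bounded size, with each vertex in $O(d)$ of them, such that for every admissible $L$ the set $A_1\cup L$ can be partitioned into matchings, one serving each station.
\end{lemma}

\nib{Proof.} Write each square from Lemma \ref{squares} as $Q=Q^+-Q^-$, and give it a station containing its two tails and two heads. This station makes four \emph{requests}, one for each pair in $Q$. Give each $xy\in R$ a station with tail $x$ and head $y$, which makes one request, for $xy$.

Given an admissible $L$, choose a sublist of squares with sum $1_L-1_{L_0}$. The \emph{active} requests of $Q$ are those for $Q^+$ if $Q$ is in the sublist, and those for $Q^-$ otherwise. The request of an edge of $R$ is active if that edge is not in $L$. The numbers of active requests for the various pairs are then given by the vector
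\[\sum_QQ^-+(1_L-1_{L_0})+(1_R-1_L),\]
which does not depend on $L$.

Consider a pair $xy$ with $t\ge1$ requests, of which $t'$ are active. Take the graph of Lemma \ref{template} and identify the requests with $t$ vertices of $Y_2$. Delete $t'$ other vertices of $Y_2$. Regard the remaining $t-t'$ vertices of $Y_2$, and all those of $Y_1$, as new requests for $xy$ that are always active. Each has its own station, with tail $x$ and head $y$. We call the vertices of $X$ \emph{resources}. For every admissible $L$, the active requests can be perfectly matched to the resources.

For each resource $r$ choose edges $xa_r$ and $b_ry$ of $B$, and create a station with tail $b_r$ and head $a_r$. For each request $q$ adjacent to $r$, choose vertices $u,w$ and edges $b_ru,\,wu,\,wa_r$ of $B$. Add the tails $b_r,w$ and heads $a_r,u$ to the station of $q$. Add the tail $w$ and head $u$ to the station of $r$. Let $A_1$ be the set of all chosen edges.

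We need the edges to be distinct, and the vertices within each station to be distinct. There are $O(dn)$ choices to make. So if we never choose a vertex more than $C_1d$ times, for a large constant $C_1$, then at most $10^{-6}n$ vertices become unavailable. Each vertex then lies in $O(d)$ stations and chosen edges. Hence (\ref{link}) lets us make all the choices greedily.

Given $L$, match the active requests to the resources, and distribute the edges belonging to each adjacent pair $q,r$ as follows.
\[\begin{array}{l|l|l}
&\text{station of }q&\text{station of }r\\\hline
q\text{ is matched to }r&xa_r,\ b_ry,\ wu&b_ru,\ wa_r\\
q\text{ is not matched to }r&b_ru,\ wa_r&wu
\end{array}\]
Give each edge of $L$ to its own station. Then every edge of $A_1\cup L$ is used once and every station is served. \qed

\subsection{Devices}

When a station is placed inside a copy of $H$, changing its matching permutes some pieces of the cycle. We undo this with a small sorting network. Sorting networks were used to link paths in tournaments in \cite{KLOP}, and exchanges between two cycles along an alternating $4$-cycle appear in \cite{KO}.

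A \emph{switch} is a complete bipartite digraph from two tails to two heads. A \emph{device} consists of \emph{strands} $1,\dots,j$ and a sequence of vertex-disjoint stations, called its \emph{layers}. Each layer involves some of the strands, and has one tail and one head assigned to each of them. Every layer after the first involves just two strands.

A matching serving a layer defines a permutation of the strands. It sends $k$ to $k'$ if the tail of $k$ is matched to the head of $k'$, and fixes the strands that are not involved. The device is \emph{closed} by a choice of matchings if applying these permutations in order gives the identity.

\begin{lemma}\label{devices}
There are an absolute constant $C$, a set $A_0\subseteq B$ and a list of devices as follows. Each device has at most $C$ vertices, and each vertex is in at most $Cd$ devices. For every admissible $L$, the set $A_0\cup L$ can be partitioned into matchings, one serving each layer, so that every device is closed.
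\end{lemma}

\nib{Proof.} Start with Lemma \ref{stations}. Add an unused complete bipartite digraph in $B$ from three tails to three heads, and three stations on these six vertices. Its nine edges can be split either into three even perfect matchings or into three odd ones.

For a station with $j$ tails, take a bounded sequence of transpositions of $[j]$ such that every permutation is the product of a subsequence, as in bubble sort. Form a device whose first layer is the station, followed by a new switch in $B$ for each transposition. Whatever matching serves the station, we can choose one matching from each switch to close the device.

Let $S_1,\dots,S_N$ be all these switches. We must also use their other matchings. Choose further switches $S'_1,\dots,S'_{N-1}$. For $1\le k\le N$ form a device with two strands and layers $S'_{k-1},S_k,S'_k$, omitting those that do not exist. Every switch now belongs to two devices, which will receive complementary matchings. The new switches can be chosen greedily as in Lemma \ref{stations}, since the available part of $B$ always has $\Omega(n^2)$ edges. Let $A_0$ consist of $A_1$ and all the new edges.

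Given $L$, serve the stations and close the devices of the first kind. Then choose the matchings of $S'_1,\dots,S'_{N-1}$ in turn to close all the remaining devices except the last. Changing the matching of any one $S_k$ would change whether the last device is closed. So this depends only on the parity of the number of transpositions used in devices of the first kind. That parity is determined by the product of the signs of the permutations given by the stations. We can reverse the product by changing the splitting of the nine extra edges, so one of the two splittings closes every device. \qed

\section{Proof of Theorem \ref{main}}

We continue with the notation of Section 3. Choose constants
\[0<\alpha\ll\mu\ll\eta\ll\lambda\ll\sigma,1/C.\]
Split $I$ into unions of groups $I_1,I_2,I_3$ with $|I_1|=\lambda n+O(1)$ and $|I_3|=(\mu+\alpha)n+O(1)$.

Independently put each edge of $G_0$ into at most one of $L_0$, $L_1$, $B$ and $G_1$, with probabilities $2\eta$, $2\mu$, $1/3$ and $1/3$. Let $R=L_0\cup L_1$. With high probability $L_0$, $L_1$ and $G_1$ have densities $\eta$, $\mu$ and $1/6$, the digraph $G_1$ is $10^{-10}$-rich, and $R$ is $10^{-8}\eta^2$-rich. By Lemma \ref{ks}, $G_0$ has at least $n^2/60$ edges from $N^-_{G_0}(a)$ to $N^+_{G_0}(b)$ for all $a,b$. So $B$ also satisfies (\ref{link}) with high probability, by Azuma's inequality. Fix such a choice and apply Lemma \ref{devices} with $d=2\eta n$.

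\nib{Step 1: placing the absorber.} Traverse $H$ in a direction in which at least half the edges point forwards. By the pigeonhole principle there is a spaced family of $\Omega(n)$ subpaths, called \emph{tracks}, which each have $4C$ positions, begin with a forward edge, and have the same sequence of types. They therefore have the same sequence of edge directions. The implicit constant depends only on $C$.

To \emph{place} a device in copy $i$, allot an unused track to each of its strands. Number the layers from $0$. For each layer $h$ and each strand involved in it, put into $M_i$ the edge between positions $4h+1$ and $4h+2$ of the track. Let $\psi_i$ map the tail and head of this edge to the corresponding tail and head of the layer. For $\psi_i$ to respect $\chi_i$, the vertices of the device must have certain common types, which do not depend on the tracks chosen. By (\ref{types}) they have these types for at least $\sigma^C\lambda n/2$ indices $i\in I_1$.

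Place the devices greedily, so that each copy receives at most $\lambda n$ of them and these are vertex-disjoint. At each step at most $C^2d+Cd/\lambda+O(1)$ indices are excluded, so this is possible as $\eta\ll\lambda$. The sets $M_i$ are spaced. Apply Lemma \ref{pack}(ii) to $G_1$ and $I_1$, and let $A$ consist of $A_0$ and the edges of $G_1$ that are used. Let $F_1$ be the part of $F$ belonging to $I_1$.

\nib{Claim.} For every admissible $L$, the digraph $A\cup F_1\cup L$ decomposes into $|I_1|$ copies of $H$, in which the types of the vertices are given by the $\chi_i$, $i\in I_1$.

\medskip
To see this, distribute $A_0\cup L$ among the layers by Lemma \ref{devices}. Add the matchings of each device to the embedding of $H-M_i$ in which it was placed. Consider a device whose layers give the permutations $\pi_0,\dots,\pi_b$. If we travel along track $k$ and cross layer $h$, we continue along track $\pi_h(k)$. This holds for $h=0$ because the first edge points forwards. For $h>0$ it holds whichever way the edge points, since $\pi_h$ is its own inverse.

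All tracks have the same edge directions, so the path that starts on track $k$ has the same pattern as track $k$. As the device is closed, it also ends on track $k$. These paths partition the images of the tracks of the device. Hence we obtain a copy of $H$, which proves the claim.

\nib{Step 2: covering most of the edges.} By the claim for $L=L_0$ and (\ref{bal}), the digraph $A\cup L_0$ has density $\lambda$. So $G_2=G_0-A-R$ has density $p=1/2-\lambda-\mu$, and is $10^{-8}$-rich. It is independent of the permutations for $I_2$, and $|I_2|=(p-\alpha)n+O(1)$. Lemma \ref{pack}(i) gives edge-disjoint $i$-embeddings of $H$ in $G_2$ for all $i\in I_2$. By (\ref{bal}), the set $E$ of unused edges of $G_2$ has density $\alpha$.

\nib{Step 3: moving the leftover into the reserve.} Regard each edge of $E$ as a device with one strand and one layer. Place these devices in the copies indexed by $I_3$ as in Step 1, with at most $\mu n$ in each copy. For each edge, (\ref{types}) gives at least $\sigma^2\mu n/2$ suitable indices, and only $O(\alpha n/\mu)$ are excluded. Since $\mu\ll\eta$, we can apply Lemma \ref{pack}(ii) to $R$ and $I_3$. Restoring the edges of $E$, we obtain edge-disjoint copies of $H$ for $i\in I_3$ that cover $E$ and otherwise lie in $R\cup F$.

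\nib{Step 4: absorbing.} Let $L$ be the set of unused edges of $R$. The edges of $T'$ not covered in Steps 2 and 3 form $A\cup F_1\cup L$. By property 1 of Lemma \ref{scheme}, the outdegree and indegree of a vertex $v$ in this digraph are $\sum_{i\in I_1}(1\pm\chi_i(v))$. By the claim, the same is true in $A\cup F_1\cup L_0$. Hence $L$ is admissible, and the claim completes the decomposition of $T'$. This is the required contradiction. \qed

\section{Concluding remarks}

Our argument gives no explicit value of $n_0$. It would be interesting to know for which $n$ Theorem \ref{main} holds; this includes Kelly's conjecture for small orders.

One can also prescribe different orientations $H_1,\dots,H_m$ for the $m$ cycles. New obstructions then appear. For instance, it is impossible for exactly one of the $H_i$ to be non-directed, as a source of one cycle must be a sink of another. We do not know a characterisation of the sequences that decompose every regular tournament.

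Finally, one could let $H$ be a spanning union of several oriented cycles, which would give a version of the Oberwolfach problem for regular tournaments. The absorber of Section 5 does not depend on $H$, but placing it requires many long subpaths. The case in which all the cycles are short therefore needs a different approach.

\begin{thebibliography}{99}
\bibitem{BKLO} B. Barber, D. K\"uhn, A. Lo and D. Osthus, Edge-decompositions of graphs with high minimum degree, \emph{Adv. Math.} 288 (2016).
\bibitem{BMPP} J. B\"ottcher, R. Montgomery, O. Parczyk and Y. Person, Embedding spanning bounded degree graphs in randomly perturbed graphs, \emph{Mathematika} 66 (2020).
\bibitem{DP} M. Delcourt and L. Postle, Refined absorption: a new proof of the existence conjecture, arXiv:2402.17855.
\bibitem{EGJ} S. Ehard, S. Glock and F. Joos, Pseudorandom hypergraph matchings, \emph{Combin. Probab. Comput.} 29 (2020).
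\bibitem{FL} A. Ferber and E. Long, Packing and counting arbitrary Hamilton cycles in random digraphs, \emph{Random Structures Algorithms} 54 (2019).
\bibitem{GJKKO} S. Glock, F. Joos, J. Kim, D. K\"uhn and D. Osthus, Resolution of the Oberwolfach problem, \emph{J. Eur. Math. Soc.} 23 (2021).
\bibitem{Gr} M. Gromov, Singularities, expanders and topology of maps, Part 2, \emph{Geom. Funct. Anal.} 20 (2010).
\bibitem{HT} R. H\"aggkvist and A. Thomason, Oriented Hamilton cycles in oriented graphs, in \emph{Combinatorics, Geometry and Probability}, Cambridge University Press, 1997.
\bibitem{Ha} F. Havet, Oriented Hamiltonian cycles in tournaments, \emph{J. Combin. Theory Ser. B} 80 (2000).
\bibitem{KSt} P. Keevash and K. Staden, The generalised Oberwolfach problem, \emph{J. Combin. Theory Ser. B} 152 (2022).
\bibitem{KSu} P. Keevash and B. Sudakov, Triangle packings and 1-factors in oriented graphs, \emph{J. Combin. Theory Ser. B} 99 (2009).
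\bibitem{Ke} L. Kelly, Arbitrary orientations of Hamilton cycles in oriented graphs, \emph{Electron. J. Combin.} 18 (2011).
\bibitem{KSi} J. Koml\'os and M. Simonovits, Szemer\'edi's regularity lemma and its applications in graph theory, in \emph{Combinatorics, Paul Erd\H{o}s is Eighty}, Vol. 2, 1996.
\bibitem{KLOP} D. K\"uhn, J. Lapinskas, D. Osthus and V. Patel, Proof of a conjecture of Thomassen on Hamilton cycles in highly connected tournaments, \emph{Proc. London Math. Soc.} 109 (2014).
\bibitem{KO} D. K\"uhn and D. Osthus, Hamilton decompositions of regular expanders: a proof of Kelly's conjecture for large tournaments, \emph{Adv. Math.} 237 (2013).
\bibitem{KOT} D. K\"uhn, D. Osthus and A. Treglown, Hamilton decompositions of regular tournaments, \emph{Proc. London Math. Soc.} 101 (2010).
\bibitem{Mo} R. Montgomery, Spanning trees in random graphs, \emph{Adv. Math.} 356 (2019).
\bibitem{Moon} J. W. Moon, \emph{Topics on Tournaments}, Holt, Rinehart and Winston, 1968.
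\bibitem{RRS} V. R\"odl, A. Ruci\'nski and E. Szemer\'edi, A Dirac-type theorem for 3-uniform hypergraphs, \emph{Combin. Probab. Comput.} 15 (2006).
\bibitem{Th} A. Thomason, Paths and cycles in tournaments, \emph{Trans. Amer. Math. Soc.} 296 (1986).
\bibitem{Va} L. G. Valiant, A scheme for fast parallel communication, \emph{SIAM J. Comput.} 11 (1982).
\end{thebibliography}

\end{document}
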